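\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\EE{\mathbb{E}}\def\HH{\mathbb{H}}\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}\def\RR{\mathbb{R}}\def\TT{\mathbb{T}}
\def\bB{\mathbf{B}}\def\bK{\mathbf{K}}\def\bQ{\mathbf{Q}}
\def\cD{\mathcal{D}}\def\cG{\mathcal{G}}\def\cM{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{\bfseries Kendall's problem in the hyperbolic plane:\\ Schwarzian limit and sharp threshold for roundness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the zero cell of a Poisson line tessellation with intensity $\gamma$ in the hyperbolic plane, conditioned to have area at least $v$, as $\gamma$ and $v$ tend to infinity. In the Euclidean plane such a cell is asymptotically a disc, as D.\,G.~Kendall conjectured. We prove that in the hyperbolic plane this is true if and only if $v/\gamma\to0$. When $v$ is proportional to $\gamma$, the shape remains random. We show that it converges to the Schwarzian field theory, the law on circle diffeomorphisms that describes the boundary in Jackiw--Teitelboim gravity. In the same regime we determine the tail of the area up to a factor $1+o(1)$ and identify its prefactor with the Schwarzian partition function. The proofs rest on an exact description of the cell by a weighted random walk bridge.
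\end{abstract}

\section{Introduction and main results}

An isometry invariant Poisson process of lines cuts the hyperbolic plane $\HH^2$ into random convex cells. We write $Z_o$ for the cell around a fixed point $o$, and $A$, $L$, $r$ and $R$ for its area, perimeter, inradius and circumradius. The intensity $\gamma$ is normalized as in \cite{BT}, so that a segment of length $s$ is met by $2\gamma s/\pi$ lines on average. The cell is almost surely bounded precisely when $\gamma\ge\pi/2$, see \cite{PB} and, for higher dimensions, \cite{BGR}. Its mean area and other mean values are known \cite{BHT,GKT}. B\"uhler and Th\"ale \cite{BT} recently found the second moment in closed form. They deduced mean-field behaviour at the critical intensity and Euclidean behaviour as $\gamma\to\infty$.

Moments of fixed order leave open how rare large cells are and what they look like. This is Kendall's problem. In the Euclidean plane a cell conditioned on $A\ge v$ is asymptotically a disc as $v\to\infty$. This was proved by Kovalenko \cite{Kov} and extended to all dimensions by Hug, Reitzner and Schneider \cite{HRS}. By scaling, one may equally fix $v$ and let $\gamma\to\infty$. In $\HH^2$ there is no scaling, and the problem has two parameters. Herold \cite{Herold} treated the limit $\gamma\to\infty$ with $v$ fixed, in which the cell again becomes round. We let both parameters grow, at arbitrary relative speed.

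A convex polygon with perimeter $L$ is avoided by all lines with probability $e^{-\gamma L/\pi}$. If the boundary of a disc of area $v$ is displaced smoothly by a distance of order one, keeping the area fixed, its perimeter grows only by an amount of order $1/v$. This suggests a transition when $v$ is of order $\gamma$. The difficulty is that the cell has about $\gamma^{1/3}v$ sides. At the transition their entropy is of order $\gamma^{4/3}$, while the effect in question is of order one. The classical approach through stability of the isoperimetric inequality treats this entropy as an error term, so it cannot reach the transition.

Our first result describes the cell at the transition. Let $\TT=\RR/\mathbb Z$, identified with the ideal boundary of $\HH^2$, and let $G=\mathrm{PSL}(2,\RR)$ act on it by M\"obius maps. The \emph{Schwarzian measure} with parameter $\sigma^2$ is a finite measure on $C^1$-diffeomorphisms $\varphi$ of $\TT$ modulo post-composition with $G$. Formally, its density is
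\[
\exp\Big(-\frac1{2\sigma^2}\int_\TT\Big[\Big(\frac{\varphi''}{\varphi'}\Big)^2-4\pi^2\varphi'^2\Big]\Big).
\]
It was constructed by Bauerschmidt, Losev and Wildemann \cite{BLW}, following Belokurov and Shavgulidze \cite{BSh}. We recall the definition in Section \ref{sec:schw}. The following quantities depend only on the class of $\varphi$:
\begin{gather*}
\cD_\varphi(s,t)=\frac{|\sin\pi(\varphi(t)-\varphi(s))|}{\pi\sqrt{\varphi'(s)\varphi'(t)}},\\
r_\varphi=-\min_{g\in G}\max_\TT\log(g\circ\varphi)',\qquad
R_\varphi=-\max_{g\in G}\min_\TT\log(g\circ\varphi)'.
\end{gather*}
The function $\cD_\varphi$ determines all cross-ratios of $\varphi$, and hence its class.

Let $y(s)$, $s\in\TT$, run counterclockwise through $\partial Z_o$ at constant speed, from a uniformly chosen starting point. With $d_h$ the hyperbolic distance, put
\[
\cD(s,t)=\frac2v\sinh\frac{d_h(y(s),y(t))}2 .
\]
This function determines $Z_o$ up to isometry.

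\begin{theorem}[Schwarzian limit]\label{thm:limit}
Let $\gamma,v\to\infty$ with $\pi v/\gamma\to\sigma^2\in(0,\infty)$, and let $\varphi$ be distributed according to the normalized Schwarzian measure with parameter $\sigma^2$. Conditionally on $A\ge v$,
\[
\Big(\cD,\ r-\log\frac v\pi,\ R-\log\frac v\pi\Big)\longrightarrow(\cD_\varphi,\ r_\varphi,\ R_\varphi)
\]
in distribution in $C(\TT^2)\times\RR^2$.
\end{theorem}

Seen from a suitable centre, the point $y(s)$ thus has polar coordinates close to $\big(\log\frac{v}{\pi\varphi'(s)},\,2\pi\varphi(s)\big)$. The reciprocal of $\cD_\varphi$ is the basic observable of the Schwarzian theory, and its moments are known explicitly \cite{Losev}.

In physics, the Schwarzian theory describes the boundary of a large disc in Jackiw--Teitelboim gravity \cite{MSY}. It is predicted to govern long random loops in $\HH^2$ that are rewarded for their area. See \cite{KS} for Brownian loops, \cite{SY} for self-avoiding loops and \cite{Ferrari} for immersed discs. Theorem \ref{thm:limit} proves a statement of this kind for a classical model of stochastic geometry. In related mathematical work, the Schwarzian action has been expressed through the length and area of deterministic curves \cite{VWW} and obtained from a continuum limit of ideal polygons \cite{Chekhov}. A scaling limit for flat Jackiw--Teitelboim gravity is proved in \cite{Ang}.

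Our second result gives the probability of the conditioning event. It involves a rate $\lambda=\lambda(\gamma)$, which is defined by an explicit equation in Section \ref{sec:exc} and satisfies
\[
c\gamma^{1/3}\le\gamma/\pi-\lambda\le C\gamma^{1/3}
\]
for large $\gamma$, with absolute constants $c,C>0$.

\begin{theorem}[Exact tail asymptotics]\label{thm:tail}
Let $\gamma,v\to\infty$ with $v/\gamma$ bounded away from $0$ and $\infty$. Then
\[
\PP(A\ge v)\sim\sqrt{2\gamma}\;v^{-3/2}\exp\Big(\frac{2\pi\gamma}v-\lambda\,(v+2\pi)\Big).
\]
\end{theorem}

The factor in front of $e^{-\lambda(v+2\pi)}$ is $1/(2\gamma)$ times the partition function $(2\pi/\sigma^2)^{3/2}e^{2\pi^2/\sigma^2}$ of Stanford and Witten \cite{SW}, evaluated at $\sigma^2=\pi v/\gamma$.

Our third result shows that this regime separates round cells from cells that are far from round. For large $r$, the areas of the circumscribed and the inscribed disc have ratio $(1+o(1))e^{R-r}$. So $R-r\to0$ is the hyperbolic form of Kendall's conjecture.

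\begin{theorem}[Sharp threshold for roundness]\label{thm:threshold}
Let $\gamma,v\to\infty$ and condition on $A\ge v$.
\begin{itemize}
\item[(a)] If $v/\gamma\to0$, then $R-r\to0$ in probability.
\item[(b)] If $v/\gamma$ converges in $(0,\infty)$, then $R-r$ converges in distribution to a random variable with values in $(0,\infty)$.
\item[(c)] If $v/\gamma\to\infty$, then $R-r\to\infty$ in probability.
\end{itemize}
\end{theorem}

Up to isometries, the typical cell has the law of $Z_o$ reweighted by $1/A$.

\begin{corollary}[Typical cell]\label{cor:typical}
Theorems \ref{thm:limit} and \ref{thm:threshold} also hold for the typical cell.
\end{corollary}

The proofs follow the angle between $\partial Z_o$ and the circles centred at $o$. In a suitable time parametrization, the duration of this angle process is exactly $A+2\pi$. Up to an explicit weight, the process splits into independent excursions, which absorb the entropy of the sides. An approximate shift symmetry fixes the variance of the resulting random walk, and the remaining weight becomes the Schwarzian potential. For the use of polar descriptions of Poisson cells and of Markov processes along random convex chains in the Euclidean plane, we refer to Calka \cite{Calka} and Groeneboom \cite{Gro}.

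The method is planar. In dimension $d\ge3$ the heuristic cost of a deformation is $\gamma v^{(d-3)/(d-1)}$, which does not decay with $v$. We therefore expect different behaviour there, but prove nothing about it.

Section \ref{sec:prelim} collects background material. Section \ref{sec:bridge} develops the random walk description. Theorems \ref{thm:limit} and \ref{thm:tail} are proved in Section \ref{sec:main}, and Theorem \ref{thm:threshold} and Corollary \ref{cor:typical} in Section \ref{sec:threshold}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\beta=\gamma/\pi$ is assumed to be large. The letters $c,C$ denote positive constants which may change from line to line, with subscripts indicating dependence on parameters. We write $\mathbf m[f;\mathcal A]$ for the integral of $f$ over $\mathcal A$ with respect to a measure $\mathbf m$, and $\osc f=\max f-\min f$.

\subsection{The hyperbolic plane}

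We use polar coordinates $(\rho,\theta)$ around $o$, in which the area element is $dx=\sinh\rho\,d\rho\,d\theta$. The distance $d$ between $(\rho,\theta)$ and $(\rho',\theta')$ satisfies
\begin{equation}\label{eq:cos}
\sinh^2\frac d2=\sinh^2\frac{\rho-\rho'}2+\sinh\rho\,\sinh\rho'\,\sin^2\frac{\theta-\theta'}2 .
\end{equation}
A line $H$ is determined by its \emph{foot} $(p,\vartheta)$, the point of $H$ nearest to $o$. The invariant measure on lines is $dH=\cosh p\,dp\,d\vartheta$. The lines meeting a convex body have measure equal to its perimeter. For lines that cross a given line at position $s$ and angle $\phi\in(0,\pi)$, one has
\begin{equation}\label{eq:dH}
dH=\sin\phi\,d\phi\,ds .
\end{equation}
These facts, the formulas of Steiner and Poincar\'e, and the following Bonnesen-type argument are classical, see \cite{San}.

\begin{lemma}\label{lem:bonnesen}
Consider a convex polygon with area $A$, perimeter $L$ and inradius $r$, and put $T=A+2\pi$. Then $e^{-r}\le4\pi/T$ or $e^{-2r}\le(L-T)/T$.
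\end{lemma}
\begin{proof}
Let $s$ lie strictly between the inradius and the circumradius. Almost every disc of radius $s$ that meets the polygon has at least two boundary points in common with it. The centres of these discs fill the area $T\cosh s+L\sinh s-2\pi$, by Steiner's formula. The number of common boundary points integrates to $4L\sinh s$, by Poincar\'e's formula. Letting $s\downarrow r$ gives $(L-T)\sinh r\ge Te^{-r}-2\pi$, and the claim follows.
\end{proof}

\subsection{The Schwarzian measure}\label{sec:schw}

For $\xi\in C[0,1]$ with $\xi(0)=\xi(1)=0$, put
\[
\varphi_\xi(s)=\int_0^se^{\xi}\Big/\int_0^1e^{\xi},\qquad I(\xi)=\frac12\int_0^1\xi'^2,
\]
where $I(\xi)=\infty$ unless $\xi$ is absolutely continuous. Let $\mu_\sigma$ be $(2\pi\sigma^2)^{-1/2}$ times the law of $\varphi_\xi+\vartheta$, where $\xi/\sigma$ is a standard Brownian bridge and $\vartheta$ is independent and uniform on $\TT$. We use the following facts from \cite[Theorems 1, 3 and 4]{BLW}.

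\begin{proposition}\label{prop:BLW}
The measure $d\widetilde\cM_\sigma=\exp(2\pi^2\sigma^{-2}\int\varphi'^2)\,d\mu_\sigma$ is invariant under $\varphi\mapsto g\circ\varphi$ for $g\in G$. Moreover, for $0<\alpha<\pi$,
\[
\int\exp\Big(\frac{2\alpha^2}{\sigma^2}\int_\TT\varphi'^2\Big)d\mu_\sigma=\frac{\alpha}{\sin\alpha}\,\frac{e^{2\alpha^2/\sigma^2}}{\sqrt{2\pi\sigma^2}} .
\]
\end{proposition}

Let $\chi(\varphi,x)\ge0$ be invariant under the simultaneous action of $G$ on $\varphi$ and on $x\in\HH^2$, with $\int\chi(\varphi,x)\,dx=1$. The Schwarzian measure is the quotient of $\widetilde\cM_\sigma$ by $G$. On $G$-invariant functions $F$ it is given by
\[
\cM_\sigma[F]=\int F(\varphi)\,\chi(\varphi,o)\,d\widetilde\cM_\sigma .
\]
Since $G$ is unimodular, every invariant function $f(\varphi,x)\ge0$ satisfies
\begin{equation}\label{eq:unimod}
\int f(\varphi,o)\,d\widetilde\cM_\sigma=\cM_\sigma\Big[\int f(\varphi,x)\,dx\Big].
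\end{equation}
In particular $\cM_\sigma$ does not depend on $\chi$. It is also invariant under rotations of the parameter $s$, because the increments of a Brownian bridge are cyclically stationary.

For $x=(D,\theta_x)$, let $P_x(\theta)=(\cosh D-\sinh D\cos(\theta-\theta_x))^{-1}$ be the Poisson kernel. Then $\varphi_x':=P_x(2\pi\varphi)\,\varphi'$ is the derivative of $g\circ\varphi$ for every $g\in G$ with $gx=o$. From now on we take
\begin{equation}\label{eq:chiphi}
\chi(\varphi,x)\ \text{ proportional to }\ \big(1-\max\log\varphi_x'-r_\varphi\big)_+ .
\end{equation}
We have $\max\varphi'_x\ge e^D\min\varphi'$ and $\min\varphi_x'\le e^{-D}\max\varphi'$. Hence only points with $D\le\osc\xi+1$ enter the definitions of $r_\varphi$, $R_\varphi$ and $\chi(\varphi,o)$ for $\varphi=\varphi_\xi$, and these three quantities are continuous in $\xi$. As $\int\varphi_x'=1$, we have $r_\varphi\le0\le R_\varphi$, and $r_\varphi=R_\varphi$ holds only for $\varphi\in G$.

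The next computation follows \cite{BLW}. We repeat it because Theorem \ref{thm:tail} depends on our normalization.

\begin{lemma}\label{lem:mass}
We have $\cM_\sigma[1]=\sqrt{2\pi}\,\sigma^{-3}e^{2\pi^2/\sigma^2}$.
\end{lemma}
\begin{proof}
Put $f=\varphi'\circ\varphi^{-1}$, so that $\int_\TT1/f=1$. The mean of $P_x^2$ over the circle is $u=\cosh D$. Hence $\int\varphi_x'^2=u\,f_u(\theta_x)$, where $f_u$ is the convolution of $f$ with a probability kernel that concentrates at a point as $u\to\infty$. Therefore
\[
\eps\int\exp\Big(-\eps\int\varphi_x'^2\Big)dx=\eps\int_1^\infty\!\int_0^{2\pi}e^{-\eps uf_u(\theta)}\,d\theta\,du
\]
tends to $2\pi$ as $\eps\downarrow0$. By Jensen's inequality it is at most $2\pi$. Take $\eps=2(\pi^2-\alpha^2)/\sigma^2$, apply \eqref{eq:unimod} and Proposition \ref{prop:BLW}, and let $\alpha\uparrow\pi$. Fatou's lemma shows that $\cM_\sigma$ is finite, and dominated convergence gives its mass.
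\end{proof}

We also need the following known inequality, compare \cite{EHL,VWW}.

\begin{lemma}\label{lem:var}
We have $2\pi^2\int\varphi_\xi'^2-I(\xi)\le2\pi^2$, with equality only if $\varphi_\xi\in G$.
\end{lemma}
\begin{proof}
Assume $I(\xi)<\infty$, write $\varphi=\varphi_\xi$ and put $w=(\varphi'\circ\varphi^{-1})^{1/2}$. Then $I(\xi)=2\int w'^2$ and $\int\varphi'^2=\int w^2$. The function $\zeta=w\exp(i\pi\varphi^{-1})$ satisfies $\zeta(1)=-\zeta(0)$ and $\int|\zeta'|^2=\int w'^2+\pi^2$. Expanding it in a Fourier series gives $\int|\zeta'|^2\ge\pi^2\int|\zeta|^2$, which is the claim. Equality forces $\zeta(t)=ae^{i\pi t}+be^{-i\pi t}$. Then $\exp(2\pi i\varphi^{-1}(t))=\zeta/\bar\zeta$ is a M\"obius function of $e^{2\pi it}$.
\end{proof}

\subsection{Hyperbolic Poisson line processes}

The line process has intensity measure $\beta\,dH$. By the multivariate Mecke formula,
\begin{equation}\label{eq:mecke}
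\EE F(Z_o)=\sum_{n\ge3}\frac{\beta^n}{n!}\int F(P)\,e^{-\beta L(P)}\,dH_1\cdots dH_n ,
\end{equation}
where we integrate over those lines that carry the sides of a convex $n$-gon $P$ around $o$. The mass transport principle \cite[Theorem 5.2]{BS} allows us to move the origin inside the cell: for isometry invariant $f\ge0$,
\begin{equation}\label{eq:mtp}
\EE\int_{Z_o}f(Z_o,x)\,dx=\EE[A\,f(Z_o,o)].
\end{equation}
We also note that $A=\int(\cosh\rho-1)\,d\theta\le\int\sinh\rho\,d\theta\le L$, the integrals being taken along $\partial Z_o$.

\begin{lemma}\label{lem:perimeter}
For $\ell\ge2\pi$ we have $\PP(L\ge\ell)\le\exp(-\beta\ell+4\beta^{1/3}\ell)$.
\end{lemma}
\begin{proof}
Suppose $L\le\ell$. Number the sides counterclockwise, starting with the one nearest to $o$. This side contains its foot. Its distance $p$ from $o$ satisfies $2\pi\sinh p\le\ell$, so its line ranges over a set of measure at most $\ell$. Starting from the foot, describe the other $j$ lines successively by \eqref{eq:dH}. The distances travelled sum to at most $\ell$. The exterior angles sum to at most $A+2\pi\le2\ell$. Using $\sin\phi\le\phi$ in \eqref{eq:mecke}, we obtain
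\[
\PP(\ell-1/\beta\le L\le\ell)\le\beta\ell\,e^{1-\beta\ell}\sum_{j\ge0}\beta^j\,\frac{\ell^j}{j!}\,\frac{(2\ell)^{2j}}{(2j)!}\le\beta\ell\,e^{1-\beta\ell+3\beta^{1/3}\ell}.
\]
Summing over consecutive intervals of length $1/\beta$ proves the lemma.
\end{proof}

\section{The zero cell as a random walk bridge}\label{sec:bridge}

\subsection{An exact formula}

Traverse the boundary of a convex polygon around $o$ counterclockwise, with arc length $s$. Define $\psi\in(-\pi/2,\pi/2)$ by $d\rho/ds=\sin\psi$. Along a side whose line has distance $p$ from $o$, we have $\sinh\rho\cos\psi=\sinh p$. Thus $\psi$ increases along each side and vanishes at the foot. At a vertex it drops by the exterior angle.

We introduce the time $t$ for which $\psi$ increases at unit speed along the sides, and the \emph{height} $h=\log\sinh\rho$. Differentiating the relation above gives
\begin{equation}\label{eq:ode}
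dh=\tan\psi\,dt,\qquad ds=\tanh\rho\,\sec\psi\,dt,\qquad d\theta=\frac{dt}{\cosh\rho}.
\end{equation}
One full turn therefore takes the time $\int\cosh\rho\,d\theta=A+2\pi$.

Accordingly, a \emph{path} is a function with values in $(-\pi/2,\pi/2)$ of the form
\[
\psi(t)=t-\sum_{i:\,t_i\le t}\phi_i,\qquad 0\le t\le\tau:=\phi_1+\dots+\phi_n,
\]
where $n\ge1$, $\phi_i>0$ and $0<t_1<\dots<t_n<\tau$. It starts and ends at $0$. We write $b_i=\psi(t_i-)$ and $a_i=\psi(t_i)$, and we let $N$ be the number of zeros of $\psi$ in $(0,\tau]$. Further, put
\[
\nu(\psi)=\beta(\sec\psi-1),\qquad U=n+\int_0^\tau\nu(\psi)\,dt,\qquad
\Delta=\int_0^\tau\tan\psi\,dt=\sum_{i=1}^n\log\frac{\cos a_i}{\cos b_i}.
\]
A path that leaves $[-\frac12,\frac12]$ has to drift through $[0,\frac12]$ or through $[-\frac12,0]$. Hence
\begin{equation}\label{eq:small}
U\le c\beta\quad\Longrightarrow\quad|\psi|\le\tfrac12 .
\end{equation}
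For a parameter $\omega>0$, to be fixed below, define a measure on paths with any number of jumps by
\[
d\bK=\exp\Big(-\omega\tau-\int_0^\tau\nu(\psi)\,dt\Big)\prod_{i=1}^n\frac{\beta\sin\phi_i}{\sqrt{\cos a_i\cos b_i}}\,dt_i\,d\phi_i .
\]

A \emph{loop} is a path with $\Delta=0$ and $\tau>2\pi$. Since $\cosh^2\rho=1+e^{2h}$, each loop has exactly one initial height $h(0)$ for which \eqref{eq:ode} gives $\theta(\tau)-\theta(0)=2\pi$. The resulting curve is closed, star-shaped and locally convex, so it bounds a convex polygon. Loops thus correspond to convex polygons around $o$, up to rotation, with a marked side that contains its foot. There are $N$ such sides. With $\rho_i=\rho(t_i)$, we give a loop the weight
\begin{equation}\label{eq:W}
W=\frac{2\pi}{\int\tanh^2\rho\,d\theta}\;\prod_{i=1}^n\tanh\rho_i\;\exp\Big(\beta\int_0^\tau(1-\tanh\rho)\sec\psi\,dt\Big).
\end{equation}
In what follows, all measures have continuous densities in finitely many coordinates and all constraints are submersions. The symbol $\delta$ has its usual meaning, given by the coarea formula.

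\begin{proposition}\label{prop:exact}
For every rotation invariant function $F\ge0$,
\[
\EE F(Z_o)=\int_{2\pi}^\infty e^{-(\beta-\omega)T}\;\bK\Big[\frac{WF}N\,\delta(\tau-T)\,\delta(\Delta)\Big]\,dT .
\]
The polygons in the inner integral have area $T-2\pi$.
\end{proposition}
\begin{proof}
In \eqref{eq:mecke}, number the sides counterclockwise, starting with a marked one. This replaces $1/n!$ by $1/N$. Add a line $H_{n+1}$ and constrain it to equal $H_1$. In the coordinates $(h,\theta)$ of the foot, $dH=e^h\,dh\,d\theta$. By \eqref{eq:dH} and \eqref{eq:ode}, for given $H_i$,
\[
dH_{i+1}=\sin\phi_i\,\tanh\rho_i\,\sec b_i\,dt_i\,d\phi_i .
\]
The feet of $H_1$ and $H_{n+1}$ are reached at the times $0$ and $\tau$. Therefore
\[
dH_1\cdots dH_n=dh(0)\,d\theta(0)\;\delta(\Delta)\;\delta\Big(\int_0^\tau\frac{dt}{\cosh\rho}-2\pi\Big)\prod_{i=1}^n\sin\phi_i\,\tanh\rho_i\,\sec b_i\,dt_i\,d\phi_i .
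\]
The derivative of $\int dt/\cosh\rho$ with respect to $h(0)$ is $-\int\tanh^2\rho\,d\theta$. Integrating over $h(0)$ and $\theta(0)$ thus produces the first factor in \eqref{eq:W}. On $\{\Delta=0\}$ we have $\prod\sec b_i=\prod(\cos a_i\cos b_i)^{-1/2}$. Finally, by \eqref{eq:ode},
\begin{equation}\label{eq:L}
\beta L=\beta\tau+\int_0^\tau\nu(\psi)\,dt-\beta\int_0^\tau(1-\tanh\rho)\sec\psi\,dt .
\end{equation}
Collecting the factors gives the formula.
\end{proof}

\subsection{Excursions and their variance}\label{sec:exc}

Let $\bQ$ be the restriction of $\bK$ to \emph{excursions}, that is, to paths with $N=1$. Cutting a path at its zeros identifies $\bK$ with $\sum_{N\ge1}\bQ^{\otimes N}$.

Let $X$ be the Markov process on $[0,\pi/2)$ that starts at $0$, increases at unit speed, and jumps from $b$ to $a\in(0,b)$ at rate $\beta\sec b\,\sin(b-a)\,da$. Its total jump rate at $b$ is exactly $\nu(b)$. Put $S_t=\int_0^t\tan X$.

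An excursion consists of a positive part, one jump across $0$, and a negative part. Reverse the negative part in time and sign, and let $t_+$ and $t_-$ be the durations of the two parts. If a part has jumps from $b_i$ to $a_i$ and terminal value $b$, then
\[
(\cos b)^{-1/2}\prod_i(\cos a_i\cos b_i)^{-1/2}=e^{-S/2}\,\sec b\,\prod_i\sec b_i ,
\]
where $S$ is its height increment. Also $\sin(a+b)\sec a\sec b=\tan a+\tan b$. Consequently, $\bQ$ is obtained by stopping two independent copies $X^\pm$ of $X$ at times $t_\pm$ with the weight
\begin{equation}\label{eq:Q}
\beta\,\big(\tan X^+_{t_+}+\tan X^-_{t_-}\big)\exp\Big(-\omega(t_++t_-)-\tfrac12\big(S^+_{t_+}+S^-_{t_-}\big)\Big)\,dt_+\,dt_- .
\end{equation}
Here $\tau=t_++t_-$ and $\Delta=S^+_{t_+}-S^-_{t_-}$. In particular, $(\tau,\Delta)$ and $(\tau,-\Delta)$ have the same distribution. We now fix $\omega$ so that $\bQ$ is a probability measure, and we define the rate in Theorem \ref{thm:tail}:
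\begin{equation}\label{eq:lambda}
2\beta\;\EE\int_0^\infty e^{-\omega t-S_t/2}\,dt\;\cdot\;\EE\int_0^\infty\tan X_t\;e^{-\omega t-S_t/2}\,dt=1,\qquad\lambda=\beta-\omega .
\end{equation}

\begin{lemma}\label{lem:exc}
Equation \eqref{eq:lambda} has a unique solution, and $c\beta^{1/3}\le\omega\le4\beta^{1/3}$. Put $Y=\beta^{1/3}\tau+U$. For a small absolute constant $\eps>0$, the image of $e^{\eps Y}\bQ$ under $(\beta^{1/3}\tau,\beta^{2/3}\Delta)$ has total mass at most $C$ and density at most $C$.
\end{lemma}
\begin{proof}
Let $V(b)=1+x$, where $x=\beta^{1/3}\tan b$. The landing point $a$ of a jump from $b$ has a decreasing density on $(0,b)$, and $\tan a\le(a/b)\tan b$. So the mean of $V(a)$ is at most $1+x/2$. For $0\le\eps\le1/10$,
\[
V'+\nu\,\big(e^\eps(1+x/2)-V\big)+\eps\nu V\le\beta^{1/3}\sec^2b-\tfrac14\nu\,(x-1)\le6\beta^{1/3}.
\]
For the last step, use $\nu\le\beta^{1/3}x^2/2$ if $x\le2$. If $x\ge2$, use $\sec^2b\le1+(\sec b-1)(2+\tan b)$ and $2+\tan b\le\frac18\beta\tan b$.

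Let $U_t$ be the number of jumps of $X$ up to time $t$ plus $\int_0^t\nu(X)$. By Dynkin's formula, $X$ does not explode, $\EE V(X_t)\le1+6\beta^{1/3}t$, and $\EE[V(X_t)e^{U_t/10}]\le e^{6\beta^{1/3}t}$. H\"older's inequality then gives
\begin{equation}\label{eq:lyap}
\EE\big[V(X_t)e^{\eps U_t}\big]\le(1+6\beta^{1/3}t)\,e^{60\eps\beta^{1/3}t}.
\end{equation}
Since $\beta(\tan a+\tan b)\le\beta^{2/3}V(a)V(b)$, we deduce from \eqref{eq:Q} that
\begin{equation}\label{eq:moment}
\bQ[e^{\eps Y}]\le e^\eps\Big(\int_0^\infty(1+6s)\,e^{(61\eps-\omega\beta^{-1/3})s}\,ds\Big)^2 .
\end{equation}
Taking $\eps=0$, we see that $\bQ[1]$ is finite for all $\omega>0$ and smaller than $1$ for $\omega=4\beta^{1/3}$. It is continuous and strictly decreasing in $\omega$.

For a lower bound, restrict to $t_-\le\beta^{-1/3}$ and to $X^-$ having no jump until that time. As $\EE S_t\le3t^2$, this gives $\bQ[1]\ge c\beta^{1/3}\int_0^1e^{-\omega t}dt$ for $\omega\le4\beta^{1/3}$. The right-hand side exceeds $1$ when $\omega$ is a small multiple of $\beta^{1/3}$. This proves the first claim, and \eqref{eq:moment} gives the bound on the mass.

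For given $X^\pm$, the map $(t_+,t_-)\mapsto(\tau,\Delta)$ is injective, with Jacobian $\tan X^+_{t_+}+\tan X^-_{t_-}$. So the density of $(\tau,\Delta)$ under $e^{\eps Y}\bQ$ is at most $\beta e^{\eps+(\eps\beta^{1/3}-\omega)\tau}(\EE e^{\eps U_\tau})^2$. By \eqref{eq:lyap} this is at most $C\beta$ for small $\eps$.
\end{proof}

Put $\bar\tau=\bQ[\tau]$. By Lemma \ref{lem:exc}, $\bar\tau$ is of order $\beta^{-1/3}$, and the variances of $\beta^{1/3}\tau$ and $\beta^{2/3}\Delta$ are bounded away from $0$ and $\infty$. The elementary inequality $\beta^{2/3}|\tan\psi|\le\beta^{1/3}+2\nu(\psi)$ shows that $h$ varies by at most $2\beta^{-2/3}Y$ within an excursion. For $j$ independent excursions, Bernstein's inequality and its maximal form therefore give
\begin{equation}\label{eq:bern}
\bQ^{\otimes j}(\tau<j\bar\tau/2)\le e^{-cj},\qquad
\bQ^{\otimes j}(\osc h\ge y)\le C\exp\Big(-c\min\Big\{\frac{\beta^{4/3}y^2}j,\ \beta^{2/3}y\Big\}\Big).
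\end{equation}

To identify the variance of $\Delta$, we use an approximate Cameron--Martin formula.

\begin{lemma}\label{lem:shift}
Let $u\in C_c^1(0,t_0)$ satisfy $|u|,|u'|\le\eta\le1/10$. For a path $\psi$ with $\tau\ge t_0$ and $|\psi|\le1/2$, let $\tilde\psi$ be obtained by moving each jump time $t_i$ to $t_i-u(t_i)$. This map is injective, preserves $\tau$, and satisfies
\[
d\bK(\tilde\psi)=\exp\Big(\beta\int u\,dh-\frac\beta2\int u^2\,dt+O\big(\eta U+\beta t_0\eta^3\big)\Big)\,d\bK(\psi).
\]
\end{lemma}
\begin{proof}
We have $\tilde\psi(t-u(t))=\psi(t)-u(t)$, and the jump sizes are unchanged. Each factor in the product defining $\bK$, including $dt_i$, is multiplied by $1+O(\eta)$. By Taylor's formula, on $[0,t_0]$,
\[
\nu(\psi-u)(1-u')=\nu(\psi)-\beta u\tan\psi+\tfrac12\beta u^2+O\big(\eta\,\nu(\psi)+\beta\eta^3\big).
\]
Integration over $t$ gives the result.
\end{proof}

\begin{lemma}\label{lem:variance}
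We have $\beta\,\bQ[\Delta^2]/\bar\tau\to1$ as $\beta\to\infty$.
\end{lemma}
\begin{proof}
Pass to a subsequence along which the ratio converges to some $D\in(0,\infty)$. Concatenate independent excursions until the total duration exceeds $1$. The resulting law is the restriction of $\bK$ to paths with $\tau\ge1$ and no zero in $[1,\tau)$. Fix $\kappa\in C_c^\infty(0,1)$ with $\int\kappa^2=1$. By Donsker's theorem, $J=\beta^{1/2}\int\kappa\,dh$ converges in law to a centred Gaussian variable $J_\infty$ with variance $D$. Moreover, $U=O(\beta^{1/3})$ in probability.

Apply Lemma \ref{lem:shift} with $u=\beta^{-1/2}\kappa$ on the event $\{U\le\beta^{2/5}\}$, which is allowed by \eqref{eq:small}. The error term is $o(1)$, and $J(\tilde\psi)=J(\psi)-1+o(1)$. The image of this event contains $\{U\le\beta^{3/8}\}$, so both the event and its image have probability tending to $1$. Hence
\[
\EE f(J_\infty)=\EE\big[f(J_\infty-1)\,e^{J_\infty-1/2}\big]\qquad\text{for all }f\in C_c(\RR).
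\]
Letting $f\uparrow1$ gives $1=e^{(D-1)/2}$.
\end{proof}

\subsection{Estimates for the bridge}

Let $q_N$ be the density of $(\tau,\Delta)$ under $\bQ^{\otimes N}$. Define a probability measure $\bB_T$ on loops of duration $T$ by
\[
z(T)=\sum_{N\ge1}\frac{q_N(T,0)}N,\qquad z(T)\,d\bB_T=\frac1N\,\delta(\tau-T)\,\delta(\Delta)\,d\bK .
\]
It is invariant under cyclic permutations of the excursions. Proposition \ref{prop:exact} now reads
\begin{equation}\label{eq:exact}
\EE F(Z_o)=\int_{2\pi}^\infty e^{-\lambda T}z(T)\,\bB_T[WF]\,dT .
\end{equation}
We put
\[
M=T/\bar\tau,\qquad\sigma_T^2=T/\beta,\qquad\xi(s)=h(0)-h(Ts)\quad(0\le s\le1).
\]
Thus $M$ is of order $\beta^{1/3}T=\beta^{4/3}\sigma_T^2$. All statements below refer to arbitrary sequences along which $\beta\to\infty$ and $T\to\infty$. In particular, they hold uniformly when $T$ varies by a factor $1+o(1)$.

\begin{lemma}\label{lem:bridge}
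\begin{itemize}
\item[(i)] We have $Tz(T)\sim(2\pi\sigma_T^2)^{-1/2}$. Under $\bB_T$, the process $\xi/\sigma_T$ converges in law to a standard Brownian bridge.
\item[(ii)] Let $0<\eta<1$. Then $\bB_T(|N-M|>\eta M/2)\le e^{-c_\eta M}$. If $\mathcal A$ depends only on the first $(1-\eta)M$ excursions, then $\bB_T(\mathcal A,\,|N-M|\le\eta M/2)\le C_\eta\,\bQ^{\otimes\NN}(\mathcal A)$.
\item[(iii)] For $y\ge CM$ we have $\bB_T(U\ge y)\le e^{-cy}$.
\item[(iv)] Let $\sigma_T\to\infty$. For every $K$ we have $\bB_T(\osc\xi\le K)\le e^{-c_K\sigma_T^2}$. For every $\eps>0$ there is $K$ with $\bB_T(\osc\xi\le K)\ge e^{-\eps\sigma_T^2}$.
\end{itemize}
\end{lemma}
\begin{proof}
The centred steps $(\beta^{1/3}(\tau-\bar\tau),\beta^{2/3}\Delta)$ have uncorrelated coordinates, uniformly bounded densities and uniformly bounded exponential moments. Their characteristic functions are therefore bounded in $L^2$, and bounded in modulus by $\exp(-c\min\{|\cdot|^2,1\})$. So the local limit theorem for densities \cite[\S19]{BR} holds uniformly in $\beta$. In particular $q_N\le C\beta/N$. Split the walk into two halves, and apply this bound to one half and Bernstein's inequality to the other. With $m=t/\bar\tau$, this gives
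\begin{equation}\label{eq:qN}
q_N(t,y)\le\frac{C\beta}N\exp\Big(-c\,\frac{(N-m)^2}{N+m}\Big).
\end{equation}
For $N=1$, the same bound is contained in Lemma \ref{lem:exc}.

Summing the local limit theorem over $N$, with \eqref{eq:qN} controlling the tails, we find
\[
z(T)\sim\frac1{M\bar\tau\sqrt{2\pi M\,\bQ[\Delta^2]}} .
\]
By Lemma \ref{lem:variance}, this is the first claim in (i). It also shows that $z(T)$ is of order $\beta M^{-3/2}$. The first claim in (ii) now follows from \eqref{eq:qN}.

Let $j=\lfloor(1-\eta)M\rfloor$. On $\{|N-M|\le\eta M/2\}$, the first $j$ excursions have the density
\[
\frac1{z(T)}\sum_{|N-M|\le\eta M/2}\frac{q_{N-j}(T-\tau,-\Delta)}N
\]
with respect to $\bQ^{\otimes j}$. By \eqref{eq:qN} it is at most $C_\eta$, which completes (ii). By the local limit theorem, it differs from $\eta^{-1/2}\exp(-\Delta^2/(2\eta\sigma_T^2))$ by a term that tends to zero in probability. This is the density of the Brownian bridge with respect to Brownian motion on $[0,1-\eta]$. Donsker's theorem and the law of large numbers for the durations give convergence on that interval. Tightness on $[0,1]$ follows by cyclic invariance. This proves (i).

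For (iii), Lemma \ref{lem:exc} shows that the density of $(\tau,\Delta)$ under $e^{\eps U}\bQ^{\otimes N}$ is at most $\beta C^N$. This handles the terms with $N\le c'y$ if $c'$ is small. The remaining terms are covered by \eqref{eq:qN}.

For the upper bound in (iv), divide the first $M/2$ excursions into blocks of $\lceil C_K\beta^{4/3}\rceil$ excursions. Under $\bQ^{\otimes\NN}$, the height changes by more than $K$ over each block with probability at least $1/2$, independently. There are at least $c_K\sigma_T^2$ blocks, and (ii) applies.

For the lower bound, let $k=\lceil\eps'\sigma_T^2\rceil$ and $j=M/k$, and consider $N$ with $|N-M|\le\sqrt j$. Divide the excursions into $k$ almost equal blocks. Require the walk with the centred steps to be within $\sqrt j$ of the origin between consecutive blocks. Each block then has transition density at least $c/j$. This remains true if we also require $\osc h\le C\beta^{-2/3}\sqrt j$ within the block, as one sees by splitting it into halves and using \eqref{eq:bern}. These loops have $\bB_T$-probability at least
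\[
\frac1{z(T)}\cdot\frac{\sqrt j}{2M}\cdot\frac{\beta c^k}j\ge c^{k+1}.
\]
They satisfy $\osc\xi\le C/\sqrt{\eps'}$. It remains to choose $\eps'$ small.
\end{proof}

\begin{lemma}\label{lem:ld}
Let $\sigma_T\to0$. For every closed set $\mathcal C\subset\{\xi\in C[0,1]:\xi(0)=\xi(1)=0\}$,
\[
\limsup\sigma_T^2\log\bB_T(\xi\in\mathcal C)\le-\inf_{\mathcal C}I .
\]
\end{lemma}
\begin{proof}
We have $I(\xi)=\sup(\int\kappa\,d\xi-\frac12\int\kappa^2)$, with the supremum over $\kappa\in C_c^\infty(0,1)$. By the standard covering argument \cite[Section 4.5]{DZ}, it suffices to prove exponential tightness at speed $\sigma_T^{-2}$ together with
\begin{equation}\label{eq:chernoff}
\limsup\sigma_T^2\log\bB_T\Big(\int\kappa\,d\xi\ge y\Big)\le\frac12\int\kappa^2-y,\qquad y\in\RR .
\end{equation}
Passing to subsequences, we distinguish two cases.

\emph{Case 1: $T/\beta^{1/3}\to\infty$.} Then $\sigma_T^{-2}=o(M)$ and $\sigma_T^{-2}=o(\beta^{2/3})$. By Lemma \ref{lem:bridge}(ii), we may treat any $(1-\eta)M$ consecutive excursions as independent. Outside an event of probability $e^{-c_\eta M}$, the $i$-th excursion ends within $\eta T$ of the time $i\bar\tau$, for all $i$. Exponential tightness follows by applying \eqref{eq:bern} to blocks of $\eta M$ excursions. It also follows that $\int\kappa\,d\xi=-\int\kappa'\xi$ is exponentially equivalent to $-\sum_i\kappa(i/M)\Delta_i$, where $\Delta_i$ is the increment of the $i$-th excursion. For $s=o(\beta^{2/3})$ we have $\log\bQ[e^{s\Delta}]\sim s^2\bQ[\Delta^2]/2$, and $M\,\bQ[\Delta^2]\sim\sigma_T^2$ by Lemma \ref{lem:variance}. Chernoff's bound gives \eqref{eq:chernoff}.

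\emph{Case 2: $T=O(\beta^{1/3})$.} Now $M=O(\sigma_T^{-2})$, and powers of $\beta$ are negligible at our speed. By Lemma \ref{lem:bridge}(iii), we may restrict to $U\le K\sigma_T^{-2}$ with $K$ large. This bound is $o(\beta)$, so $|\psi|\le1/2$ and $I(\xi)=\frac T2\int\tan^2\psi\,dt\le CK$. This gives exponential tightness.

Next we remove the two constraints. Cut the loop at its penultimate jump, which occurs after time $T-2$ and lands at some point $a$. For given earlier jumps, the map $(b_n,a_n)\mapsto(\tau,\Delta)$ is injective, with Jacobian $\tan b_n-\tan a_n$. Integrating out the last jump against the two delta functions therefore leaves a factor of at most $\beta w(a)$, where
\[
w(a)=\exp\Big(-\int_{\min\{a,0\}}^0(\nu(b)+\omega)\,db\Big).
\]
On the other hand, the cut path can be completed without constraints. If $a<0$, let it drift to $0$, which has weight $w(a)$. If $a>0$, let it jump into $(-1/\beta,0)$ within time $1/\beta$ and then drift to $0$, which has total weight at least $c\beta^{-2}$. Put $f=\exp(\sigma_T^{-2}\int\kappa\,d\xi)$, which depends only on the cut path. Then
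\[
\bB_T\big[f;\,U\le K\sigma_T^{-2}\big]\le\beta^C\,\bK\big[f;\,U\le2K\sigma_T^{-2},\ |\tau-T|\le3\big].
\]
Apply Lemma \ref{lem:shift} with $u(t)=-\kappa(t/T)/T$. Its error term is $O(\sigma_T^{-2}/T)$. So the last integral is at most
\[
\exp\Big(\sigma_T^{-2}\Big(\frac12\int\kappa^2+o(1)\Big)\Big)\,\bK(\tau\le T+3).
\]
Since $\bK(\tau\le T+3)\le CM$ by \eqref{eq:bern}, this proves \eqref{eq:chernoff}.
\end{proof}

\section{The Schwarzian regime: Proof of Theorems \ref{thm:limit} and \ref{thm:tail}}\label{sec:main}

\subsection{Moving the origin to the centre}

In this subsection $\gamma$ and $v$ tend to infinity at arbitrary speeds. Put $T_0=v+2\pi$ and $\Pi=\lambda e^{\lambda T_0}\,\PP(A\ge v)$. We begin with a lower bound.

\begin{lemma}\label{lem:lower}
If $\sigma_{T_0}$ is bounded, then $\log\Pi\ge(2\pi^2-o(1))\sigma_{T_0}^{-2}-O(1)$. If $\sigma_{T_0}\to\infty$, then $\log\Pi\ge-o(\sigma_{T_0}^2)$.
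\end{lemma}
\begin{proof}
Call $x\in Z_o$ \emph{central} if its distances to the points of $\partial Z_o$ differ by at most $K$. Two central points are at distance at most $K$, as one sees by extending the segment between them to the boundary. So the central points fill an area of at most $C_K$. The origin is central if $\osc\xi\le K$, because $|d\rho|\le|dh|$. By \eqref{eq:mtp} and \eqref{eq:exact},
\[
\PP(A\ge v)\ge c_K\int_{T_0}^{T_0+1}e^{-\lambda T}\,Tz(T)\,\bB_T[W;\,\osc\xi\le K,\ U\le CM]\,dT .
\]
On this event $\cosh\rho\ge c_KT$, by \eqref{eq:ode}. Also $1-\tanh\rho\ge1/(2\cosh^2\rho)$, and $\int dt/\cosh^2\rho\ge4\pi^2/T$ by the Cauchy--Schwarz inequality. Hence
\[
\log W\ge2\pi^2\sigma_T^{-2}-C_KM/T^2=(2\pi^2-o(1))\sigma_T^{-2}.
\]
Now apply parts (i), (iii) and (iv) of Lemma \ref{lem:bridge}.
\end{proof}

Since $\beta-\lambda\ge c\beta^{1/3}$, the lemma gives $\PP(A\ge v)\ge e^{-\beta T_0}$ in all regimes. With $T=A+2\pi$, define
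\[
\cG=\{L\le T(1+C_0\beta^{-2/3})\}.
\]
By \eqref{eq:L} we have $\beta(L-T)\le U$. So by Lemma \ref{lem:bridge}(iii) we can fix $C_0\ge6$ such that $\bB_T(\cG)\to1$. By Lemma \ref{lem:perimeter}, conditionally on $A\ge v$ we have $L\le T_0(1+C_0\beta^{-2/3})$ with probability tending to $1$. In that case $\cG$ occurs, and $A\le L$ gives
\begin{equation}\label{eq:T1}
T\le T_1:=T_0(1+C_0\beta^{-2/3})+2\pi=(1+o(1))\,v .
\end{equation}

For a convex polygon $Z$ with inradius $r$, let $\chi(Z,x)$ be the probability density on $Z$ proportional to $(1+d_h(x,\partial Z)-r)_+$. We abbreviate $\chi=\chi(Z,o)$. If $r\ge1$, then $\chi\le C$. If $\chi>0$, then $\rho\ge r-1$ on the whole boundary. Apply \eqref{eq:mtp} with this density, and then \eqref{eq:exact}. For bounded isometry invariant $F$ we obtain
\begin{equation}\label{eq:centred}
\EE[F(Z_o);A\ge v]=\int_{T_0}^{T_1}e^{-\lambda T}(T-2\pi)\,z(T)\,\bB_T[W\chi F;\cG]\,dT+o\big(\PP(A\ge v)\big).
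\end{equation}

The next lemma expresses the geometry of the polygon in terms of $\xi$.

\begin{lemma}\label{lem:approx}
Fix $K$, take $\theta(0)=0$ and write $\varphi=\varphi_\xi$. The following hold uniformly over loops in $\cG$ with $\osc\xi\le K$, and over $s\in[0,1]$.
\begin{itemize}
\item[(i)] We have $\rho(Ts)=\log(T/\pi)-\log\varphi'(s)+o(1)$ and $\theta(Ts)=2\pi\varphi(s)+o(1)$. The arc length up to time $Ts$ is $(s+o(1))L$.
\item[(ii)] We have $r=\log(T/\pi)+r_\varphi+o(1)$, $R=\log(T/\pi)+R_\varphi+o(1)$ and $\chi=\chi(\varphi,o)+o(1)$.
\item[(iii)] We have $\log W=(2\pi^2+o(1))\sigma_T^{-2}\int\varphi'^2+o(1)-e$, where $0\le e\le C_Kn/T^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $\int dt/\cosh\rho=2\pi$, the function $\cosh\rho$ is of order $T$. Hence $1/\cosh\rho=(1+o(1))e^{-h}$, and so
\[
\frac1{\cosh\rho(Ts)}=(1+o(1))\,\frac{2\pi\varphi'(s)}T .
\]
On $\cG$ we also have $\int(\sec\psi-1)\,dt\le L/\min\tanh\rho-T=o(T)$. Together with \eqref{eq:ode}, this gives (i). It also gives (iii), because $1-\tanh\rho\sim1/(2\cosh^2\rho)$.

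A point $x$ of the polygon is within $\max\rho-d_h(o,x)$ of the boundary. Every point $x\in\HH^2$ has distance at least $\min\rho+d_h(o,x)$ from some boundary point. So only points with $d_h(o,x)\le K+1$ enter the definitions of $r$, $R$ and $\chi$. For such $x$, by \eqref{eq:cos} and (i), the distance to the boundary point at time $Ts$ is
\[
\rho(Ts)-\log P_x(\theta(Ts))+o(1)=\log(T/\pi)-\log\varphi_x'(s)+o(1).
\]
Comparing with \eqref{eq:chiphi} and the definitions of $r_\varphi$ and $R_\varphi$, we obtain (ii).
\end{proof}

\subsection{Uniform integrability}

The weight $W$ is large when the boundary comes close to $o$. In the presence of the factor $\chi$, this happens only if the inradius is small. We show that a small inradius forces the height to oscillate strongly, which costs more than $W$ can gain.

\begin{lemma}\label{lem:ball}
Consider a loop with $\rho\ge1$, and let $1\le a\le b\le T$. Suppose that $\osc\rho\le K$ on every cyclic time interval of length $a$, and that $\osc\rho\le1$ on some interval $\mathcal J$ of length $b$. Then $r\ge\frac12\log(ab)-C_K$.
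\end{lemma}
\begin{proof}
Let the midpoint of $\mathcal J$ have polar coordinates $(\rho_0,0)$. By \eqref{eq:ode}, each half of $\mathcal J$ subtends an angle of at least $cbe^{-\rho_0}$. In particular $b\le Ce^{\rho_0}$. Consider a boundary point $(\rho,\theta)$ outside $\mathcal J$, with $|\theta|\le\pi$. Both arcs joining it to the midpoint contain a half of $\mathcal J$, and so last at least $a/2$. Hence
\[
|\theta|\ge cbe^{-\rho_0}\qquad\text{and}\qquad|\theta|\ge c_Kae^{-\rho}.
\]
Put $s=\frac12\log(ab)-C$, with $C$ so large that $D=\rho_0-s\ge1$. We may assume $s>0$, so that $x=(D,0)$ lies in the polygon. Boundary points in $\mathcal J$ have distance at least $s-1$ from $x$. By \eqref{eq:cos}, any other boundary point has a distance $d$ from $x$ with
\[
e^d\ge ce^{\rho+D}\theta^2\ge c_K\,ab\,e^{-s}\ge c_Ke^s .
\]
So the polygon contains a disc of radius $s-C_K$ around $x$.
\end{proof}

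\begin{lemma}\label{lem:ui}
Suppose that $\sigma_T$ is bounded, and allow constants to depend on this bound. Then
\begin{equation}\label{eq:Wbound}
W\le\exp(C\beta e^{-r})\qquad\text{on }\cG\cap\{\chi>0\}.
\end{equation}
Moreover,
\[
\lim_{K\to\infty}\ \limsup\ \bB_T\big[W\chi;\ \cG,\ r\le\log T-K\big]=0 .
\]
\end{lemma}
\begin{proof}
On $\cG$, Lemma \ref{lem:bonnesen} gives $e^{-r}\le C(T^{-1}+\beta^{-1/3})$. If also $\chi>0$, then $\rho\ge r-1$, and therefore
\[
\int\nu(\psi)\,dt\le\beta\big(L\coth(r-1)-T\big)\le C\big(\beta^{1/3}T+\beta/T\big).
\]
We use $1-\tanh\rho\le2e^{-2\rho}$ and $\int e^{-\rho}dt\le2\pi$ in \eqref{eq:W}. This gives
\[
\log W\le C+C\beta e^{-r}+Ce^{-2r}\big(\beta^{1/3}T+\beta/T\big).
\]
Since $T=O(\beta)$ and $e^r\le T$, the right-hand side is at most $C\beta e^{-r}$. This proves \eqref{eq:Wbound}.

Let $K$ be large, let $k\le\log T-K$ be an integer, and put $\mathcal E_k=\cG\cap\{\chi>0,\ k\le r<k+1\}$. By Lemma \ref{lem:bonnesen}, this event is empty unless $e^{-k}\le C\beta^{-1/3}$. Define
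\[
x=\beta e^{-k},\qquad m=Te^{-k},\qquad\ell=\lceil\beta^{1/3}e^k\rceil .
\]
Then $e^K\le m\le Cx$ and $x\le C\beta^{2/3}\le C\ell$. Furthermore, $\beta^{4/3}/\ell$ is of order $x$ and $M/\ell$ is of order $m$. We will choose large integers $K_1$ and $K_2$, in this order, and then $K$. We use Lemma \ref{lem:bridge}(ii) with $\eta=1/2$. Its exceptional event has probability at most $e^{-cM}\le e^{-cmx}$.

First, cover the loop, with an overlap at its starting point, by at most $Cm$ consecutive blocks of $K_1\ell$ excursions. By \eqref{eq:bern} and cyclic invariance, outside an event of probability $Cme^{-cK_1x}$, every block lasts at least $e^k$ and has $\osc h\le K_1$. Then $\osc\rho\le2K_1$ on every time interval of length $e^k$.

Second, the first $M/2$ excursions contain at least $cm/K_2$ disjoint blocks of $K_2\ell$ excursions. Call a block \emph{flat} if it lasts at least $cK_2e^k$ and has $\osc h\le1$. Under $\bQ^{\otimes\NN}$ the blocks are independent. By \eqref{eq:bern}, each fails to be flat with probability at most $e^{-cx/K_2}$ once $K$ is large. So there is a flat block outside an event of probability $Ce^{-cmx/K_2^2}$.

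If both constructions succeed on $\mathcal E_k$, then Lemma \ref{lem:ball} gives $r\ge k+\frac12\log K_2-C_{K_1}$. For large $K_2$ this contradicts $r<k+1$. Hence
\[
\bB_T(\mathcal E_k)\le e^{-cmx}+Cme^{-cK_1x}+Ce^{-cmx/K_2^2}.
\]
With $K_1$, $K_2$ and $K$ large enough, \eqref{eq:Wbound} yields $\bB_T[W\chi;\mathcal E_k]\le Ce^{-x}$. The values of $x$ form a geometric progression whose smallest term is at least $ce^K$. Summation over $k$ completes the proof.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorems \ref{thm:limit} and \ref{thm:tail}]
Let $\pi v/\gamma\to\sigma^2\in(0,\infty)$. Let $\Phi$ be a bounded continuous function on $C(\TT^2)\times\RR^2$. Let $F(Z_o)$ be the average of $\Phi(\cD,\,r-\log(v/\pi),\,R-\log(v/\pi))$ over the starting point of the boundary parametrization. Consider any sequence $T\in[T_0,T_1]$, so that $\sigma_T\to\sigma$.

By Lemma \ref{lem:bridge}, under $\bB_T$ the process $\xi$ converges in law to $\sigma$ times a Brownian bridge, $n/T^2\to0$ in probability, and $\bB_T(\cG)\to1$. By Lemma \ref{lem:approx}(i) and \eqref{eq:cos}, the function $\cD$ started at time $0$ differs uniformly from $\cD_{\varphi_\xi}$ by a term that tends to zero in probability. Here we use tightness of $\xi$ to pass from time to arc length. Together with parts (ii) and (iii) of that lemma, this shows that $W\chi F\mathbf 1_\cG$ converges in law to
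\[
\exp\Big(\frac{2\pi^2}{\sigma^2}\int\varphi'^2\Big)\,\chi(\varphi,o)\int_\TT\Phi\big(\cD_\varphi(\cdot+s,\cdot+s),r_\varphi,R_\varphi\big)\,ds ,
\]
where $\varphi$ has law $\sqrt{2\pi\sigma^2}\,\mu_\sigma$. By Lemma \ref{lem:ui}, the variables $W\chi\mathbf 1_\cG$ are uniformly integrable. Using Lemma \ref{lem:bridge}(i) and the rotation invariance of $\cM_\sigma$, we conclude that
\[
(T-2\pi)\,z(T)\,\bB_T[W\chi F;\cG]\longrightarrow\cM_\sigma\big[\Phi(\cD_\varphi,r_\varphi,R_\varphi)\big],
\]
uniformly in $T\in[T_0,T_1]$.

Insert this into \eqref{eq:centred}, and note that $\int_{T_0}^{T_1}e^{-\lambda T}dT\sim e^{-\lambda T_0}/\beta$. For $\Phi=1$, Lemma \ref{lem:mass} gives
\[
\PP(A\ge v)\sim\frac{\sqrt{2\pi}}{\beta\sigma^3}\,e^{2\pi^2/\sigma^2}e^{-\lambda(v+2\pi)}.
\]
Since $\beta=\gamma/\pi$ and $\pi v/\gamma\to\sigma^2$, this is the formula in Theorem \ref{thm:tail}. The case in which $v/\gamma$ does not converge follows by passing to subsequences. Dividing the result for general $\Phi$ by the result for $\Phi=1$ proves Theorem \ref{thm:limit}.
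\end{proof}

\section{The threshold for roundness: Proof of Theorem \ref{thm:threshold} and Corollary \ref{cor:typical}}\label{sec:threshold}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
Part (b) follows from Theorem \ref{thm:limit}. Indeed, a Brownian bridge is not smooth, so almost surely $\varphi\notin G$ and $R_\varphi>r_\varphi$. For the other parts, let $\mathcal A$ be an isometry invariant event. By \eqref{eq:centred} and Lemma \ref{lem:bridge}(i),
\begin{equation}\label{eq:cond}
\PP(\mathcal A\mid A\ge v)\le\frac C{\sigma_{T_0}\Pi}\,\sup_{T_0\le T\le T_1}\bB_T[W\chi;\cG\cap\mathcal A]+o(1).
\end{equation}

(a) Let $\sigma_T\to0$ and $\mathcal A=\{R-r\ge\eps\}$. By Lemma \ref{lem:ui}, there is $K$ such that loops with $r\le\log T-K$ contribute at most $1$ to $\bB_T[W\chi;\cG]$. All other loops have $W\chi\le\exp(C_K\sigma_T^{-2})$ on $\cG$, by \eqref{eq:Wbound}. Since $I(\xi)\ge(\osc\xi)^2/2$, Lemma \ref{lem:ld} provides $K'$ such that those with $\osc\xi\ge K'$ also contribute at most $1$.

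By Lemma \ref{lem:approx}(ii), the remaining loops in $\cG\cap\mathcal A$ belong to the closed set
\[
\mathcal C=\{\xi:\ \osc\xi\le K',\ R_{\varphi_\xi}-r_{\varphi_\xi}\ge\eps/2\}.
\]
On $\mathcal C$ the functional $\int\varphi_\xi'^2$ is bounded and continuous. By Lemma \ref{lem:approx}(iii), Lemma \ref{lem:ld} and the upper bound in Varadhan's lemma,
\[
\limsup\sigma_T^2\log\bB_T[W\chi;\cG,\ \xi\in\mathcal C]\le\sup_{\xi\in\mathcal C}\Big(2\pi^2\int\varphi_\xi'^2-I(\xi)\Big).
\]
As $I$ has compact level sets, the supremum is attained unless it equals $-\infty$. By Lemma \ref{lem:var}, it is strictly smaller than $2\pi^2$. On the other hand, $\log\Pi\ge(2\pi^2-o(1))\sigma_{T_0}^{-2}$ by Lemma \ref{lem:lower}. So \eqref{eq:cond} tends to zero.

(c) Let $\sigma_T\to\infty$ and $\mathcal A=\{R-r\le K\}$. If $\mathcal A$ occurs and $\chi>0$, the disc of radius $r-1$ around $o$ lies in the circumscribed disc. So $o$ is within $K+1$ of the circumcentre, and $r-1\le\rho\le r+2K+1$. Hence $\cosh\rho\ge c_KT$ and $\osc\xi\le2K+3$. On $\cG$ it follows that
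\[
\log W\le C+C_K\beta L/T^2\le C+o(1).
\]
Lemma \ref{lem:bridge}(iv) now gives $\bB_T[W\chi;\cG\cap\mathcal A]\le Ce^{-c_K\sigma_T^2}$. Since $\log\Pi\ge-o(\sigma_{T_0}^2)$ by Lemma \ref{lem:lower}, the bound \eqref{eq:cond} again tends to zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:typical}]
Condition both cells on $A\ge v$. The law of the typical cell then has a density proportional to $v/A\in(0,1]$ with respect to the law of the zero cell. By \eqref{eq:T1}, $v/A\to1$ in probability. So the total variation distance between the two laws tends to zero.
\end{proof}

\end{document}
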